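\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\bC}{\mathbb C}\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}\newcommand{\bP}{\mathbb P}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}\newcommand{\cX}{\mathcal X}
\newcommand{\st}{\mathrm{s}}\newcommand{\CM}{\mathrm{CM}}\newcommand{\Chow}{\mathrm{Chow}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Supp}{Supp}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\divi}{div}
\numberwithin{equation}{section}
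\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Step}[2]{\par\smallskip\noindent\textbf{Step #1.} \emph{#2}}

\title[Projective moduli of log Calabi--Yau fibrations]{Projective moduli of log Calabi--Yau fibrations over bases of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define stability for polarized log Calabi--Yau fibrations over a base of arbitrary dimension. All stable fibrations with fixed numerical invariant, smoothable or not, form a proper Deligne--Mumford stack with projective coarse space. For fibrations over curves, this removes the hypothesis of non-degenerate type from the theorem of Inchiostro and Zhao.
\end{abstract}

\maketitle
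\tableofcontents

\section{Introduction}

Canonically polarized varieties and polarized Calabi--Yau pairs have projective moduli spaces \cite{Kol23,KX20,Bir22}. The minimal model program singles out log Calabi--Yau fibrations $(X,B)\to Z$ as the next class to study, and here one wants a compactification that remembers the morphism. Inchiostro and Zhao \cite[Theorem 1.2]{IZ26} constructed one under three restrictions. The base is a curve, $K_X+B$ is nef, and the fibration is of \emph{non-degenerate type}: it deforms to one with normal total space and horizontal polarization. They ask whether the theory extends to bases of higher dimension \cite[\S1.3.2]{IZ26}.

In this paper we give a construction that needs none of the three restrictions.

\subsection{Stable log Calabi--Yau fibrations}
Fix positive integers $d,q$ and rational numbers $v>0$, $\alpha\ge0$. Let $\cP$ be the moduli stack of stable Calabi--Yau pairs $(F,B;A)$ of dimension $d$ with $qB$ and $A$ integral and $A^d=v$. Let $P$ be its coarse space. In \S\ref{ss:det} we choose constants $\epsilon_0,k,N$ such that the $N$-th power of $\det H^0\big(F,k(K_F+B+\epsilon_0A)\big)$ is a very ample line bundle $\cO_P(1)$. Put $H=H^0(P,\cO_P(1))$.

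\begin{defn}\label{def:fib}
A \emph{log Calabi--Yau fibration} $f\colon(X,B;A)\to Z$ consists of
\begin{itemize}
\item a morphism of connected projective demi-normal schemes of positive dimension, with $f_*\cO_X=\cO_Z$, such that each component of $X$ dominates a component of $Z$;
\item effective integral divisors $qB$ and $A$ on $X$, where $A$ is $\bQ$-Cartier and $f$-ample,
\end{itemize}
subject to the following conditions:
\begin{itemize}
\item[(LCY)] $K_X+B\sim_\bQ f^*L$ for a $\bQ$-line bundle $L$ on $Z$;
\item[(Qmap)] the generic fibers belong to $\cP$, and for each generic point $z$ of the double locus of $Z$, the moduli map $\mu\colon Z\dashrightarrow P$ is regular at $z$ and $f^{-1}(z)$ lies in the double locus of $X$.
\end{itemize}
\end{defn}

On the smooth locus of $Z$ consider the torsion-free sheaf
\[V=f_*\cO_X\big(k(K_{X/Z}+B+\epsilon_0A)\big).\]
For general $h\in H$, the pullback $\mu^*h$ is a rational section of $(\det V)^{\otimes N}$. Let $G_h$ be $\frac1N$ times the closure of its divisor. The $G_h$ are effective and $\bQ$-linearly equivalent (Lemma \ref{lem:G}). We call their class $\lambda$ the \emph{determinant class}.

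\begin{defn}\label{def:stable}
A log Calabi--Yau fibration is \emph{$\alpha$-stable} if $\lambda$ is $\bQ$-Cartier and
\begin{itemize}
\item[(Sing)] for general $h$, the pair $\big(X,B+(\alpha+\epsilon)f^*G_h+\epsilon A\big)$ is slc for $0<\epsilon\ll1$;
\item[(Stab)] $L+\alpha\lambda$ is semiample, and $L+(\alpha+\epsilon)\lambda$ is ample for $0<\epsilon\ll1$.
\end{itemize}
Let $\sigma\in\bQ[s,t]$, and let $\Gamma\subset\bQ_{>0}$ be finite. The fibration has \emph{numerical invariant} $\Phi=(m,\sigma,\Gamma)$ if $\dim Z=m$, if
\[(K_X+B+sf^*\lambda+tA)^{m+d}=\sigma(s,t),\]
and if, for the contraction $Z\to W$ defined by $L+\alpha\lambda$, the volume of $\lambda$ on a general fiber over each component of $W$ lies in $\Gamma$.
\end{defn}

The set $\Gamma$ plays the same role as in \cite[Definition 1.8]{Bir22}. Our main result is the following.

\begin{thm}\label{thm:main}
For every rational $\alpha\ge0$ and every $\Phi$, the $\alpha$-stable log Calabi--Yau fibrations with numerical invariant $\Phi$ are parametrized by a proper Deligne--Mumford stack $\cM^\alpha_\Phi$ of finite type over $\bC$. Its coarse moduli space is projective, and the CM line bundle of \S\ref{sec:proj} is ample on it.
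\end{thm}

The fibrations of \cite{IZ26} live over twisted curves. Their coarse spaces are $0$-stable, and we obtain their theorem without the deformation hypothesis.

\begin{thm}\label{thm:curves}
Fix a numerical invariant $\Psi$ as in \cite[Definition 3.4]{IZ26}. All stable log Calabi--Yau fibrations in the sense of \cite{IZ26} with invariant $\Psi$, of non-degenerate type or not, are parametrized by a proper Deligne--Mumford stack of finite type with projective coarse moduli space.
\end{thm}

Theorem \ref{thm:curves} adds whole connected components to the space of \cite{IZ26}; see Example \ref{ex:nonsmooth}. As in \cite{IZ26,Bir22}, we consider families over reduced schemes, and our stacks are reduced.

\subsection{Stability conditions}
The divisors $G_h$ form a linear system, that is, a quasimap from $Z$ to $P$. In codimension one, its base locus consists of the smooth points of $Z$ with unstable fiber. For $\alpha=0$, condition (Sing) keeps the slc centers away from the base locus, and (Stab) asks $\lambda$ to be positive where $L$ is trivial. Taking $\alpha>0$ admits fibrations for which $K_X+B$ is not nef.

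In \cite{IZ26} the role of $\lambda$ is played by the Chow line bundle, which is the leading term of $\det V$ as $k\to\infty$. We show that one fixed $k$ already detects every unstable fiber (Theorem \ref{thm:key}). Thus $NG_h$ is an \emph{integral} divisor, and boundedness theorems apply to the base. For $m=1$ and $\alpha=0$ the two line bundles give the same stability condition. In other cases the condition may depend on the constants chosen.

For $m\ge2$ the limit of flat fibrations need not be flat (Example \ref{ex:nonflat}). What survives is that components dominate components, which for a smooth curve amounts to flatness.

\subsection{Comparison with existing moduli theories}
\subsubsection{Moduli of maps}
The four conditions above are modeled on those of \cite{IZ26}. That work builds on twisted stable maps \cite{AV02} and on quasimaps to stacks of Calabi--Yau pairs \cite{DLI24,ISZ25}. The weight $\alpha$ is analogous to the stability parameter for quasimaps \cite{CKM14}. We construct limits by the minimal model program, and twisted curves appear only in \S\ref{sec:curves}.

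\subsubsection{Moduli of stable minimal models}
For one choice of $h$, the triple $(X,B+(\alpha+\epsilon)f^*G_h;A)$ is a stable minimal model in the sense of \cite{Bir22}. That theory treats $G_h$ as extra data, and does not describe the limit of the morphism $f$. We show that for general $h$ the limit is again a fibration, with its own divisor $G_h$. Our boundedness proof uses Birkar's theorems and adapts his arguments from \cite{Bir21,Bir22}.

\subsubsection{Moduli of K-stable fibrations}
Quasimaps also appear in the K-moduli theory of Calabi--Yau fibrations over curves developed by Hashizume and Hattori; see \cite{Hat26,HM26}. That theory uses a different stability condition and polarizes by a line bundle.

\subsection{Outline of the paper}
In \S\ref{sec:prelim} we collect known results and prove Theorem \ref{thm:key}. In \S\ref{sec:fib} we describe a fibration away from $G_h$. This description controls the limits constructed in \S\ref{sec:val}. We prove boundedness in \S\ref{sec:bdd}, construct the stack in \S\ref{sec:stack}, and prove projectivity in \S\ref{sec:proj}. Theorem \ref{thm:curves} is proved in \S\ref{sec:curves}.

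\subsection*{Conventions}
We work over $\bC$ and follow \cite{Kol13,Kol23}. Divisors on a demi-normal scheme contain no component of the double locus. A bar denotes normalization, and the boundary of $(\bar X,\bar B)$ includes the conductor. The \emph{slc strata} of a pair are its irreducible components and its slc centers. A \emph{stable pair} is a projective slc pair with ample log canonical divisor. The volume of a point is $1$. Properties of objects over a non-closed field are meant geometrically.

\section{Preliminaries}\label{sec:prelim}

\subsection{Semi-log canonical pairs}
Marked stable pairs with fixed dimension, coefficients and volume form a proper Deligne--Mumford stack \cite[\S8.2]{Kol23}. The CM line bundle is ample on its coarse space \cite{PX17}. We also use the following fact \cite[2.79 and 4.33]{Kol23}.
\begin{itemize}
\item[(F)] If $D$ is an integral $\bQ$-Cartier relative Mumford divisor on a locally stable family over a reduced base, then $\cO(D)$ is flat over the base and commutes with base change. In particular, $D$ is Cartier if it is so on the fibers.
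\end{itemize}

\begin{thm}[{\cite[\S1]{Fuj14}, \cite[Theorem 6.3.11]{Fuj17}}]\label{thm:fujino}
Let $(X,\Delta)$ be slc, $g\colon X\to W$ projective, and $D$ an integral $\bQ$-Cartier divisor.
\begin{enumerate}
\item If $D-K_X-\Delta$ is $g$-ample, then $R^ig_*\cO_X(D)=0$ for $i>0$.
\item If it is $g$-semiample, then each associated point of $R^ig_*\cO_X(D)$ is the generic point of the image of an slc stratum.
\item Assume that $X$ is projective, $g_*\cO_X=\cO_W$ and $K_X+\Delta\sim_{\bQ,W}0$. Then an intersection of images of slc strata is a union of such images. Such an image is normal at every point lying on no smaller one.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{HX13}, \cite{FG14,HX16}}]\label{thm:hx}
Let $X\to W$ be projective.
\begin{enumerate}
\item Let $(X,\Delta)$ be $\bQ$-factorial dlt. Suppose that it has a good minimal model over an open subset of $W$ meeting the image of every lc center. Then an MMP with scaling over $W$ ends with a good minimal model.
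\item If $(X,\Delta)$ is slc and $K_{\bar X}+\bar\Delta$ is semiample over $W$, then so is $K_X+\Delta$.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{HMX13,HMX14,HMX18}]\label{thm:hmx}
Consider pairs $(X,\Delta)$ of fixed dimension with coefficients in a fixed DCC set of rational numbers.
\begin{enumerate}
\item The lc thresholds of integral divisors satisfy the ACC. The coefficients of projective lc pairs with $K_X+\Delta\equiv0$ lie in a finite set.
\item The volumes of projective lc pairs satisfy the DCC. When $K_X+\Delta$ is big, a fixed multiple defines a birational map. If the volume is also bounded above, these maps make the pairs log birationally bounded.
\item On stable pairs of fixed volume, a fixed multiple of $K_X+\Delta$ is very ample.
\end{enumerate}
\end{thm}

\subsection{Stable minimal models}
A \emph{stable minimal model} $(X,B;A)\to W$ consists of a connected projective slc pair, with $K_X+B$ semiample and defining $X\to W$, and a divisor $A\ge0$ such that $(X,B+tA)$ is stable for $0<t\ll1$. It is a \emph{stable Calabi--Yau pair} if $W$ is a point.

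\begin{thm}[Birkar]\label{thm:birkar}
Fix a dimension $n$ and a DCC set of rational coefficients.
\begin{enumerate}
\item Fix the polynomial $(K_X+B+tA)^n$ and a finite set containing the volumes of $A$ on the general fibers over the components of $W$. The corresponding stable minimal models are bounded, and there is a uniform $\tau>0$ such that $(X,B+tA)$ is stable for $0<t\le\tau$ \textup{(\cite[Theorem 1.12]{Bir22}; see also \cite[\S2.2]{IZ26})}.
\item For stable Calabi--Yau pairs with $A^n$ bounded above, $(X,B+\tau A)$ is slc for a uniform $\tau>0$ \cite[Theorem 6.4]{Bir23}. Hence the numbers $A^n$ satisfy the DCC.
\item Let $(X,B)$ be lc, and let $X\to W$ be a contraction with $K_X+B\sim_{\bQ,W}0$. For an lc center dominating $W$, the degree of its Stein factorization over $W$ is bounded in terms of $n$ alone \cite[Theorem 1.15]{Bir22}.
\end{enumerate}
\end{thm}

The stack $\cP$ is proper and Deligne--Mumford, and $P$ is projective \cite{KX20,Bir22}. On the universal family, $K+B$ is the pullback of a $\bQ$-line bundle $M$ on $P$, the Hodge bundle.

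\subsection{Determinant line bundles}\label{ss:det}
Fix a rational $\epsilon_0>0$ such that $(F,B+\epsilon_0A)$ is stable for every member of $\cP$. Choose $k\ge2$ with $q\mid k$ and $k\epsilon_0\in\bZ$, so divisible that $\cH=\cO\big(k(K+B+\epsilon_0A)\big)$ is a line bundle on the universal family $\pi$, and:
\begin{enumerate}
\item[(a)] the positive powers of $\cH$ are very ample without higher cohomology on the fibers;
\item[(b)] $\mathcal I\otimes\cH|_F$ is globally generated for the ideal $\mathcal I$ of any union of slc strata of a fiber $F$;
\item[(c)] $\det\pi_*\cH$ is an ample $\bQ$-line bundle on $P$.
\end{enumerate}
Conditions (a) and (b) can be met by boundedness. Condition (c) can be met because the CM line bundle is the leading term of these determinants. Finally choose $N>\alpha$ such that $(\det\pi_*\cH)^{\otimes N}$ descends to a very ample line bundle $\cO_P(1)$.

Let $R$ be a DVR essentially of finite type over $\bC$. Let $X$ be demi-normal, flat and projective over $R$. Let $\Delta\ge0$ be such that $K_X+\Delta$ is ample and the generic fiber is stable. We allow vertical components in $\Delta$. Choose an extension of DVRs $R\subset R'$, finite on fraction fields and with uniformizer $\varpi$, over which the generic fiber has a stable limit $(X^\st,\Delta^\st)$. If $l\Delta$ is integral and $l(K_{X^\st}+\Delta^\st)$ is Cartier, then
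\[V_l=H^0\big(X,l(K_{X/R}+\Delta)\big)\otimes_RR'\quad\text{and}\quad V^\st_l=H^0\big(X^\st,l(K_{X^\st/R'}+\Delta^\st)\big)\]
are lattices in the same vector space.

Part (1) below is a form of Viehweg's base change lemma \cite{Vie83}. The analogue of (2) for the Chow line bundle is \cite[Theorem 3.3]{WX14}, generalized in \cite[Theorem 2.17]{IZ26}. The point here is that $k$ does not depend on $X$.

\begin{thm}\label{thm:key}
\leavevmode
\begin{enumerate}
\item We have $V_l^\st\subseteq V_l$. Denote the length of the quotient by $\ell_l$.
\end{enumerate}
Assume further that $k\Delta$ is integral and that the generic fiber is $(F,B+\epsilon_0A)$ with $(F,B;A)$ in $\cP$.
\begin{enumerate}
\item[(2)] We have $\ell_k=0$ if and only if $(X,\Delta)\to\Spec R$ is a stable family.
\item[(3)] For all $i\ge1$, we have $\operatorname{rank}(V_k)\cdot\ell_{2ik}\ge i\binom{i+d}{d}\ell_k$.
\end{enumerate}
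\end{thm}

\begin{proof}
(1) The scheme $X_{R'}$ is reduced, $S_2$, and Gorenstein in codimension one. Let $\nu\colon X'\to X_{R'}$ be the normalization and $C$ the conductor. In codimension one,
\[\nu^*\omega_{X_{R'}/R'}=\omega_{X'/R'}(C),\qquad \nu_*\cO_{X'}(-C)\subseteq\cO_{X_{R'}}.\]
For a vertical prime divisor $w$ of $X'$, let $\beta_w\in\bZ_{\ge0}$ be its coefficient in $(l-1)C+l\nu^*\Delta$. View a section $\varphi$ on the generic fiber as a rational $l$-canonical form. It lies in $V_l$ as soon as $\ord_w\varphi+\beta_w\ge0$ for all $w$.

Let $a_w\ge0$ be the log discrepancy of $w$ for $(X^\st,\Delta^\st+X^\st_0)$, and let $n_w=w(\varpi)\ge1$. For $\varphi\in V_l^\st$, let $w(\varphi)\ge0$ be its order as a section of the line bundle $\cO(l(K_{X^\st/R'}+\Delta^\st))$. Then
\begin{equation}\label{eq:ord}
\ord_w\varphi=w(\varphi)+l(a_w+n_w-1)\ge0,
\end{equation}
which proves (1).

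(2) A stable family has $\ell_k=0$. Conversely, assume $\ell_k=0$, and let $E$ be a component of $X_0^\st$. By (a) and (b), some $\varphi\in V_k^\st$ is nonzero on $E$ and vanishes on every other slc stratum of the special fiber. Since $\varphi/\varpi\notin V_k$, there is a $w$ with
\[0>\ord_w(\varphi/\varpi)+\beta_w=w(\varphi)+ka_w+(k-1)(n_w-1)+\beta_w-1.\]
The first four terms on the right are non-negative integers, so they all vanish. As $a_w=0$, the center of $w$ is an slc stratum of the special fiber, by adjunction. As $w(\varphi)=0$, this stratum is $E$. Thus $w=E$, and $\beta_E=0$.

Put $\Delta'=C+\nu^*\Delta$. We have shown that $X'\dashrightarrow\bar X^\st$ is a birational contraction sending $\Delta'$ to $\bar\Delta^\st$. Hence, in divisible degrees, the log canonical ring of $(X',\Delta')$ is contained in that of $(\bar X^\st,\bar\Delta^\st)$. The opposite inclusion follows as in \eqref{eq:ord}. Both log canonical divisors are ample, so the pairs coincide. Therefore $(X',\Delta'+X_0')$ is lc. It is the crepant pullback of $(X,\Delta+X_0)$, which is then slc.

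(3) By the theory of elementary divisors, there are $\varphi\in V_k^\st\setminus\varpi V_k^\st$ and $b\ge\ell_k/\operatorname{rank}V_k$ with $\varpi^{-b}\varphi\in V_k$. Choose a component $E$ of $X_0^\st$ on which $\varphi\ne0$. By (a), there are $\binom{i+d}{d}$ sections $\psi_r\in V^\st_{ik}$ that are linearly independent on $E$. The products $\varphi^i\psi_r$ are part of a basis of $V^\st_{2ik}$, and $\varpi^{-ib}\varphi^i\psi_r\in V_{2ik}$.
\end{proof}

\section{Stable log Calabi--Yau fibrations}\label{sec:fib}

\subsection{The determinant class}
Let $f$ be a log Calabi--Yau fibration. We define $G_h$ whenever $h$ does not vanish at the images of the generic points of $Z$ and of its double locus.

\begin{lem}\label{lem:G}
The divisor $NG_h$ is integral and effective, and $NG_{h'}-NG_h=\divi\mu^*(h'/h)$. The map $\mu$ is regular on $Z\setminus\Supp G_h$. The family $(X,B+\epsilon_0A)$ is stable over every smooth codimension one point of this open set.
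\end{lem}

\begin{proof}
Apply Theorem \ref{thm:key} to the local ring of a smooth codimension one point. Over $R'$, the order of $\mu^*h$ as a section of $(\det V)^{\otimes N}$ is $N\ell_k$ plus the order of $h$ along $\Spec R'\to P$. This gives effectivity and the last assertion. The formula for the difference is clear. By (Qmap), the functions $\mu^*(h'/h)$ are regular in codimension one off $G_h$. They are regular there because $Z$ is $S_2$.
\end{proof}

If $\lambda$ is $\bQ$-Cartier, the $G_h$ vary in an algebraic family of $\bQ$-Cartier divisors. So (Sing) holds for general $h$ once it holds for one $h$.

\begin{lem}\label{lem:bc}
Let $X\xrightarrow{f}Z\to S$ be projective morphisms, with $S$ reduced and $Z$ flat over $S$. Assume that $(X,B)\to S$ is locally stable and $K_{X/S}+B\sim_{\bQ,Z}0$. Assume that $qB$ and $A$ are integral relative Mumford divisors, with $A$ $\bQ$-Cartier and $f$-ample. Suppose that each component of $X_s$ dominates a component of $Z_s$. Then $V$ is locally free and commutes with base change at each smooth point $z$ of $Z_s$ of codimension at most one.
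\end{lem}

\begin{proof}
By (F), the sheaf $\cF=\cO_X(k(K_{X/Z}+B+\epsilon_0A))$ is flat over $S$ and restricts to the analogous sheaf $\cF_s$. The latter is torsion-free, hence flat, over $\cO_{Z_s,z}$. So $\cF$ is flat over $Z$ above $z$. By Theorem \ref{thm:fujino}(1), $\cF_s$ has no higher direct images. Thus $\cF|_{X_z}$ has no higher cohomology, and we conclude by cohomology and base change.
\end{proof}

\subsection{Properties away from the base locus}
We call a prime divisor \emph{exceptional} over a scheme if its image has codimension at least two.

\begin{prop}\label{prop:structure}
Let $(X,\Theta+tA)$ be slc, where $0<t\le\epsilon_0$. Let $f\colon X\to U$ be a projective surjection onto a reduced scheme, under which components dominate components. Assume that $K_X+\Theta\sim_\bQ f^*L$, that $A$ is $f$-ample, that the generic fibers lie in $\cP$, and that the moduli map is a morphism $U\to P$. Let $\Sigma$ be a reduced divisor on $\bar U$ such that, for each codimension one point $z\in\bar U$:
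\begin{itemize}
\item if $z\notin\Sigma$, then $(\bar X,\bar\Theta+t\bar A)$ is locally stable over $z$;
\item if $z\in\Sigma$, then each component of $\bar X_z$ has coefficient one in $\bar\Theta$.
\end{itemize}
Then $(\bar U,\Sigma)$ is lc, and no component of $\lfloor\bar\Theta\rfloor$ is exceptional over $U$.
\end{prop}

\begin{proof}
Work with one component of $\bar X$ and the component of $\bar U$ below it. The stack $\cP$ has a finite cover by a scheme. So there is a finite normal cover $\rho\colon U'\to\bar U$ over which the generic fiber extends to a family $U'\to\cP$. We may assume that the components of its generic fiber are geometrically irreducible.

Let $X'$ be a normalized main component of $\bar X\times_{\bar U}U'$. Let $\Theta'$ be the crepant pullback of $\bar\Theta$ and $A'$ the pullback of $A$. Let $(X^\st,B^\st;A^\st)$ be the corresponding normalized component of the family $U'\to\cP$. It is equidimensional over $U'$.

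Over a codimension one point of $U'$, give $X'$ the boundary consisting of the horizontal part of $\Theta'$, the divisor $tA'$, and the reduced fiber. In both cases of the hypothesis, this is the crepant pullback of the analogous boundary on $\bar X$. So the pair is lc, with relatively ample log canonical divisor. The same holds on $X^\st$. By uniqueness of lc models, $X'$ and $X^\st$ agree over all codimension one points of $U'$. Hence $X'\dashrightarrow X^\st$ is a birational contraction sending $A'$ to $A^\st$.

Define $\Delta'$ by $K_{U'}+\Delta'=\rho^*(K_{\bar U}+\Sigma)$. Take a log resolution $U''$ of $(U',\Delta')$, and let $g\colon(X'',B'';A'')\to U''$ be the normalized pullback of $X^\st$. Let $(X'',\Theta'')$ be the sub-pair crepant to $(X',\Theta')$, so that $K_{X''}+\Theta''\sim_\bQ g^*L$. The divisor $\Theta''-B''$ is vertical and $\bQ$-linearly trivial over $U''$. Therefore
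\[\Theta''=B''+g^*\Delta'',\qquad K_{U''}+\Delta''\sim_\bQ(L-M)|_{U''}.\]
By the comparison in codimension one, $\Delta''$ pushes forward to $\Delta'$. It follows that $K_{\bar U}+\Sigma$ is $\bQ$-Cartier, with pullback $K_{U''}+\Delta''$. As $(X'',\Theta'')$ is sub-lc, the coefficients of $\Delta''$ are at most one. Thus $(\bar U,\Sigma)$ is lc.

Moreover $(X'',\Theta''+\epsilon_0A'')$ is sub-lc, by local stability over the smooth base $U''$ \cite[Corollary 4.55]{Kol23}. So $\ord_EA^\st=0$ for every lc place $E$ of $(X',\Theta')$.

Now let $E\subset X'$ be exceptional over $U'$. Then $E$ is contracted on $X^\st$. On the normalized graph, let $D$ be the pullback of $A^\st$ minus the pullback of $A'$. It is contracted on $X^\st$, and $-D$ is ample over $X^\st$. By the negativity lemma, $D$ is effective and contains every divisor contracted on $X^\st$. Hence $\ord_EA^\st>\ord_EA'\ge0$, and $E$ is not an lc place.
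\end{proof}

\begin{lem}\label{lem:S2}
Let $X$ be demi-normal, and let $f\colon X\to Z$ be projective with $f_*\cO_X=\cO_Z$ and $Z$ of pure dimension. Assume that components dominate components, and that no component of the double locus of $X$ is exceptional over $Z$. Then $Z$ is $S_2$.
\end{lem}

\begin{proof}
A function on an open set of $Z$ that is regular outside codimension two is regular on $\bar Z$, hence on $\bar X$. By assumption it is also regular on $X$ at the generic points of the double locus. Since $X$ is $S_2$, it is a section of $f_*\cO_X=\cO_Z$.
\end{proof}

\subsection{Examples}
\begin{exa}[Klt fibrations]
Suppose that $(X,B)$ is klt and $Z$ is $\bQ$-factorial. If $L$ is ample, then $f$ is $0$-stable. It is also $0$-stable if $L\sim_\bQ0$, $Z$ has Picard number one, and $\mu$ is not constant. A rational elliptic surface with a section and twelve irreducible nodal fibers has $\deg L=-1$. It is $\alpha$-stable when $\alpha\deg\lambda\ge1$.
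\end{exa}

\begin{exa}[Degenerate type]\label{ex:nonsmooth}
Blow up $\bP^2$ at ten points of a smooth cubic. Glue two copies along the transform of the cubic, by the identity, to get $F$ with $K_F\sim0$. Let $C$ be a smooth curve of genus at least two. Polarize $X=F\times C\to C$ by a general very ample divisor on $F$. This fibration is stable in the sense of \cite{IZ26}. The sheaf $\mathcal Ext^1(\Omega_F,\cO_F)$ is a line bundle of degree $-2$ on the double curve. So $\mathcal Ext^1(\Omega_X,\cO_X)$ has no sections, all deformations of $X$ are locally trivial, and $X$ is not of non-degenerate type.

To exclude an entire connected component, let $C$ be as before and let $F$ be any stable Calabi--Yau variety of dimension $d$ whose numbers $h^i(\cO_F)$ are not those of a normal slc Calabi--Yau variety. For instance, let $F$ be the union of the coordinate planes determined by a triangulation of the real projective plane, multiplied by the analogous union for a triangulation of the torus. We do not use this second construction; the assertion that we prove is that the locus of non-degenerate type misses an open neighborhood of $X$, and hence the irreducible components through $X$. It is in this sense that the word ``components'' after Theorem \ref{thm:curves} should be read.
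\end{exa}

\begin{exa}[Non-flat limits]\label{ex:nonflat}
Let $a_0,a_1,a_2$ be general plane quartics through a point $p$, and let $b$ be a general quartic. Consider
\[X_t=\{a_0x_0+a_1x_1+(a_2+tb)x_2=0\}\subset\bP^2\times\bP^2_x\longrightarrow\bP^2.\]
Let $A$ be cut out by a general cubic in $x$, and let $B=\frac23A$. For $t$ near $0$ the pairs are klt and $L=\cO(1)$, so they are $0$-stable. By Lemma \ref{lem:bc} they form a family in the sense of Definition \ref{def:family}. For $t\neq0$ they are $\bP^1$-bundles. The unique stable limit $X_0$ has fiber $\bP^2$ over $p$.
\end{exa}

\section{The valuative criterion of properness}\label{sec:val}

Let $R$ be the local ring of a smooth curve at a point $0$, with fraction field $K$ and uniformizer $\varpi$. We apply results about varieties by spreading out over the curve. Uniqueness of limits is proved in \S\ref{sec:stack}.

\begin{thm}[Existence of stable limits]\label{thm:limit}
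Let $f_K$ be an $\alpha$-stable fibration over $K$ with invariant $\Phi$. After a finite base change, it extends to $f\colon(X,B;A)\to Z$, with $X$ and $Z$ flat and projective over $R$, such that for some $h\in H$:
\begin{enumerate}
\item the closure $G\subset Z$ of $G_h$ is $\bQ$-Cartier, and $K_X+B\sim_\bQ f^*L$;
\item $(X,B+(\alpha+\epsilon)f^*G+\epsilon A)$ is locally stable over $R$ for $0\le\epsilon\ll1$;
\item the functions $\mu^*(h'/h)$, for $h'\in H$, are regular on $U=Z\setminus\Supp G$;
\item the special fiber $f_0$ is $\alpha$-stable with invariant $\Phi$, and $G|_{Z_0}$ is its divisor $G_h$.
\end{enumerate}
\end{thm}

\begin{proof}
\Step{1}{Choose $h$.}
By semistable reduction \cite[Theorem 7.17]{KM98}, after a base change there is a regular projective $R$-scheme $Y$ with the following properties. Its generic fiber is a log resolution of $\bar X_K$. The moduli map extends to a morphism $\mu_Y\colon Y\to P$. The fiber $Y_0$ is reduced. It forms an snc divisor together with the closures of the exceptional divisors and of the preimages of $\bar B$, $A$ and $\bigcap_h\Supp G_h$.

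Choose $h$ general, so that (Sing) holds over $K$ and $\mu_Y^*(h=0)$ is smooth and transversal to this snc divisor. Let $\Delta(s,t)$ be the closure in $Y$ of the transform of $\bar B+sf_K^*G_h+tA$ plus the reduced exceptional divisor.

There are $s_0>\alpha$ and $t_0>0$ such that $(X_K,B+sf_K^*G_h+tA)$ is slc with semiample log canonical divisor on the triangle with vertices $(\alpha,0),(s_0,0),(s_0,t_0)$. All parameters below are rational points of this triangle. The pairs $(Y,\Delta(s,t)+Y_0)$ are log smooth and lc.

\Step{2}{Construct the limit.}
We apply Theorem \ref{thm:hx}(1) three times. Each time the lc centers are horizontal over $R$, and a good minimal model exists over $K$ because $\bar X_K$ is a semiample model. We also use that a finite sequence of MMP steps remains negative for all nearby boundaries.

First run an MMP for $\Delta(\alpha,0)$ over $R$, and let $W'$ be the ample model. Next take $s_1$ slightly larger than $\alpha$, run an MMP for $\Delta(s_1,0)$ over $W'$, and let $Z'$ be the relative ample model. This is also an MMP for $\Delta(s,0)$ whenever $\alpha<s\le s_1$. Choose $s_2>\alpha$ so close to $\alpha$ that the log canonical divisor for $(s_2,0)$ is pulled back from an ample divisor on $Z'$. Finally take the lc model $\bar X$ for $\Delta(s_2,t)$ over $Z'$, with $t$ small.

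The generic fiber of $\bar X$ is $\bar X_K$, and the transform of $A$ is ample over $Z'$. So for some $t_2>0$, the model $\bar X$ is locally stable with semiample log canonical divisor on the triangle with vertices $(\alpha,0),(s_2,0),(s_2,t_2)$. It is stable in the interior.

For an interior point, the stable limit $X$ of the pair on $X_K$ exists after a base change and has normalization $\bar X$. It is determined by $\bar X$ and the gluing involution over $K$ \cite[Proposition 5.3]{Kol13}. Hence it does not depend on the point. Using three points in general position, we see that $K_X+B$, $A$ and the closure $G_X$ of $f_K^*G_h$ are $\bQ$-Cartier.

By Theorem \ref{thm:hx}(2), $K_X+B+sG_X$ is semiample for $\alpha\le s\le s_2$. For $\alpha<s<s_2$ these divisors are trivial on the same curves, so they define the same contraction $f\colon X\to Z$. Thus $K_X+B\sim_\bQ f^*L$ and $G_X=f^*G$, and $A$ is $f$-ample. This gives (1) and (2). In particular, $G_X$ contains no slc center of $(X,B+X_0)$.

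The function $\mu^*(h'/h)$ is regular on $f^{-1}(U)_K$. It is regular at the generic points of $X_0$, because these are generic points of $Y_0$, where $\mu_Y^*h\ne0$. Since $X$ is $S_2$ and $f_*\cO_X=\cO_Z$, we get (3).

\Step{3}{Components of $X_0$ dominate components of $Z_0$.}
By Theorem \ref{thm:fujino}(2), $R^1f_*\cO_X$ has no $\varpi$-torsion. Hence $f_*\cO_{X_0}=\cO_{Z_0}$, and $Z_0$ is reduced.

Let $\Sigma\subset\bar U$ be the sum of $\bar U_0$ and the closure of the conductor of $Z_K$. Proposition \ref{prop:structure} applies over $U$ with $\Theta=B+X_0$, by Lemma \ref{lem:G} and (Qmap) for $f_K$. So $(\bar U,\Sigma)$ is lc. Moreover no component of $X_0$, and no component of the double locus of $X$, is exceptional over $Z$. This proves the claim. By Lemma \ref{lem:S2}, it also shows that $Z$ is demi-normal.

At a generic point of $Z_0$, the scheme $Z$ is regular with uniformizer $\varpi$. By (2), $f$ is a family of stable Calabi--Yau pairs there. So the generic fibers of $f_0$ lie in $\cP$, and the moduli map of $f_0$ is $\mu|_{U_0}$.

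\Step{4}{Study the singular codimension one points of $Z_0$.}
Let $z$ be such a point. By Theorem \ref{thm:fujino}(3), it is the generic point of the image of an slc center of $(X_0,B_0)$. Hence $z\in U$.

Let $\cO$ be the strict henselization of the two-dimensional ring $\cO_{Z,z}$. Recall that the reduced boundary of an lc surface pair is at worst nodal \cite[Theorem 2.31]{Kol13}. If $\cO$ is normal, then $Z_0$ therefore has a node at $z$.

Otherwise, let $\cO_i$ be the local factors of the normalization. As $\cO$ is $S_2$, each $\Spec\cO_i$ contains a branch of the conductor. It also contains a branch of $(\varpi=0)$. So there is exactly one of each, and the two are regular and transversal. Thus $\cO_i$ is regular, and $\varpi$ is a uniformizer on its conductor branch. That branch therefore embeds in $\Spec\cO$. The conductor has degree two over the double locus, and $\Spec\cO$ is connected in codimension one. It follows that there are two factors, glued along these branches. Again $Z_0$ has a node at $z$.

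Let $x$ be a generic point of $f^{-1}(z)$. It has codimension one in $X_0$. Suppose that $X_0$ is regular at $x$, so that $X$ is regular there too. The strict henselization of $X$ at $x$ maps to a normalized branch of $\Spec\cO$. Both are normal of dimension two, and the closed fiber has dimension zero, so this map is surjective. Each of the two branches of $\Sigma$ thus has a curve through $x$ above it. Either $X_0$ has two branches at $x$, or, by (Qmap) for $f_K$, the double locus of $X$ contains $x$. Both are impossible. Hence $f^{-1}(z)$ lies in the double locus of $X_0$.

\Step{5}{Verify stability.}
The section $\mu^*h$ of $(\det V)^{\otimes N}$ is a unit at the generic points of $Z_0$. So its divisor on the smooth locus of $Z\to\Spec R$ is $NG$. By Lemma \ref{lem:bc} and Step 4, $G|_{Z_0}$ is the divisor $G_h$ of $f_0$. By Theorem \ref{thm:key}(2), $f_0$ is then stable over the smooth codimension one points of $U_0$.

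Proposition \ref{prop:structure} now applies to $f_0$ over $U_0$, with $\Sigma$ the conductor. By Lemma \ref{lem:S2}, $Z_0$ is $S_2$, hence demi-normal. So $f_0$ is a log Calabi--Yau fibration. Conditions (Sing) and (Stab) hold by Step 2, and $\sigma$ is constant by flatness.

Let $Z\to W$ be defined by $L+\alpha G$. As in Step 3, $W_0$ is reduced and is the corresponding model of $Z_0$. The local ring of $W$ at a generic point of $W_0$ is a DVR with uniformizer $\varpi$, and $Z$ is flat over it. So the volume of $\lambda$ on the fiber over that point equals its volume over a generic point of $W_K$. It therefore lies in $\Gamma$.
\end{proof}

\section{Boundedness of stable log Calabi--Yau fibrations}\label{sec:bdd}

\begin{thm}[Boundedness]\label{thm:bdd}
There are rational numbers $a>\alpha$, $e>0$ and an integer $j>0$ with the following property. Let $f$ be $\alpha$-stable with invariant $\Phi$, and let $h$ satisfy \textup{(Sing)}. Then $L+a\lambda$ is ample, $(X,B+af^*G_h+eA)$ is stable, and $j(K_X+B)$, $jA$ and $jf^*G_h$ are Cartier.
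\end{thm}

We cannot apply Theorem \ref{thm:birkar}(1) to $X$ until we have a uniform $a$. We find $a$ on the normalized components of the base. The first lemma puts boundaries on them.

\begin{lem}\label{lem:cbf}
Fix $n$, $u$ and a DCC set $I\subset\bQ$. There are a DCC set $I'$ and an integer $p>0$ with the following property. Let $(Y,\Theta)$ be a projective lc pair of dimension $n$ with coefficients in $I$. Let $g\colon Y\to W$ be a contraction with $K_Y+\Theta\sim_{\bQ,W}0$. Assume that an integral divisor of volume $u$ makes the generic fiber a stable Calabi--Yau pair. Let $E\ge0$ be $\bQ$-Cartier on $W$, with $(Y,\Theta+g^*E)$ lc.

Then there is a boundary $\Delta$ with coefficients in $I'$ such that $(W,\Delta+E)$ is lc and
\[p(K_Y+\Theta)\sim p\,g^*(K_W+\Delta).\]
Moreover, if $E'\ge0$ and $(W,\Delta+E')$ is lc, then $(Y,\Theta+g^*E')$ is lc.
\end{lem}

\begin{proof}
If $g$ is birational, take $\Delta=g_*\Theta$. Otherwise, by Theorem \ref{thm:hmx}(1), the generic fibers lie in finitely many stacks of stable Calabi--Yau pairs. Fix one, with coarse space $Q$. Choose $p$ such that $\cO(p(K+B))$ on the universal family is the pullback of a line bundle $pM$ on $Q$.

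Let $\mathbf B$ and $\mathbf M$ be the discriminant and moduli b-divisors of $g$ \cite{Amb04,Kol07}. We normalize $\mathbf M$ by a trivialization of $p(K_{Y/W}+\Theta)$ on the generic fiber. Let $\widetilde W$ be a high resolution of $W$, mapping to $Q$. Then $p\mathbf M_{\widetilde W}$ is the divisor of this trivialization, viewed as a rational section of $pM|_{\widetilde W}$. Indeed, this can be checked after an alteration, on a locally stable family, where the discriminant is zero.

Fix a finite cover of the stack by a normal projective scheme $Q'$. By the b-semiampleness theorem \cite[Theorem 1.5]{BFMT25}, the moduli part of an lc-trivial fibration with effective boundary is b-semiample. So $M$ is semiample on each component of $Q'$ with normal generic fiber. A main component of $\widetilde W\times_QQ'$ maps to such a component and has bounded degree over $\widetilde W$. Taking norms of sections, we see that $|p\mathbf M_{\widetilde W}|$ is free after replacing $p$ by a uniform multiple.

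Let $\Delta$ be the pushforward of $\mathbf B_{\widetilde W}+\frac1pD$, where $D$ is a general member. Its coefficients lie in a DCC set by the ACC for lc thresholds. The assertions on singularities follow from Bertini's theorem and the fact that $(Y,\Theta+g^*E')$ is lc exactly when $(\widetilde W,\mathbf B_{\widetilde W}+E'|_{\widetilde W})$ is sub-lc.
\end{proof}

The proof of the next lemma follows Birkar's treatment of lc thresholds in \cite{Bir21,Bir22}.

\begin{lem}\label{lem:top}
Fix $n$ and $r$. Consider lc stable minimal models $(Y,\Delta;G)\to W$ of dimension $n$, with $\dim W\ge1$ and $NG$ integral. Put $J=K_Y+\Delta$, and assume that $rJ$ is the pullback of a very ample Cartier divisor. Fix the volume of $G$ on a general fiber and the numbers $J^lG^{n-l}$ for $l\ge1$. Then the numbers $G^n$ satisfy the DCC.
\end{lem}

\begin{proof}
This is clear for $n=1$. Otherwise a general member of $|rJ|$ is a stable minimal model with fixed invariants, or a disjoint union of general fibers. By Theorem \ref{thm:birkar}(1) and inversion of adjunction, $(Y,\Delta+\tau G)$ is lc near it for a uniform $\tau$. So the non-lc locus lies in finitely many fibers, where $J+\tau G$ is ample.

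By the cone theorem \cite[Theorem 1.1]{Fuj11}, every $(J+\tau G)$-negative extremal ray is therefore spanned by a curve of degree at least $-2n$. Such a curve is not contracted to $W$. Hence $J+\tau G+2nrJ$ is nef. After decreasing $\tau$ uniformly, $D=J+\tau G$ is ample.

To prove the DCC we may assume that $G^n$, and hence $\vol(D)$, is bounded above. It suffices to show that $(Y,\Delta+tG)$ is lc for a uniform $t\in(0,\tau]$. Then $(J+tG)^n$ lies in a DCC set, and it differs from $t^nG^n$ by a constant.

On a log resolution of $Y$, give coefficient one to the exceptional divisors and to the components of $G$. Keep the other coefficients of $\Delta$. The resulting log canonical divisor is big, since it dominates the pullback of $J+\epsilon G$. Its volume is at most $\vol(J+NG)$, which is bounded. Resolve the images of the birational maps of Theorem \ref{thm:hmx}(2) in families. We get a log smooth pair $(Y',\Sigma)$ birational to $Y$, where $\Sigma$ contains the transforms of $\Delta$ and $G$ and all divisors exceptional over $Y$. We also get a very ample $H'$ on $Y'$ such that $bD$ minus the transform of $H'$ is big on $Y$, for a uniform $b$.

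Define $K_{Y'}+\Delta'$ and $G'$ by pulling $J$ and $G$ back to a common resolution and pushing forward. On that resolution,
\[\tau\,G'\cdot H'^{\,n-1}\le D\cdot H'^{\,n-1}\le\vol(D+H')\le(1+b)^n\vol(D).\]
So $G'$ has bounded coefficients. The coefficients of $\Delta'$ lie in $\frac1r\bZ$ and are at most one. Its components of coefficient one do not occur in $G'$. Thus $(Y',\Delta'+tG')$ is sub-lc for a uniform $t\le\tau$. Since $J+tG$ is nef, the negativity lemma shows that $(Y,\Delta+tG)$ is lc.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bdd}]
\Step{1}{Pass to the components of the base.}
Let $X_i$ be the components of $\bar X$. Let $Z_i$ and $W_i$ be their Stein factorizations over $Z$ and $W$. The volumes $v_i$ of $A$ on the general fibers of $X_i\to Z_i$ lie in a finite set, because $\cP$ is of finite type. Let $G_i$ be the pullback of $G_h$ to $Z_i$. Then $NG_i$ is integral.

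Apply Lemma \ref{lem:cbf} to $(X_i,\bar B)\to Z_i$ with $E=(\alpha+\epsilon)G_i$, and add $\alpha G_i$ to the resulting boundary. We obtain lc stable minimal models $(Z_i,\Delta_i;G_i)\to W_i$ with coefficients in a fixed DCC set, and
\[J_i:=K_{Z_i}+\Delta_i\sim_\bQ(L+\alpha\lambda)|_{Z_i}.\]
Put $\kappa_i=\dim W_i$ and $c_{i,l}=J_i^lG_i^{m-l}$. Let $u_i$ be the volume of $G_i$ on a general fiber over $W_i$, and let $w_i$ be the volume of $J_i$ on $W_i$. Then $c_{i,l}=0$ for $l>\kappa_i$, and $c_{i,\kappa_i}=u_iw_i$. The $u_i$ satisfy the DCC by Theorem \ref{thm:birkar}(2). The coefficient of $t^d$ in $\sigma$ shows that
\begin{equation}\label{eq:sum}
\textstyle\sum_iv_ic_{i,l}\quad\text{is fixed for each }l.
\end{equation}

\Step{2}{Bound the invariants of each component.}
We prove the following by descending induction on $\kappa$. The number of $i$ with $\kappa_i\ge\kappa$ is bounded, and for these $i$ the numbers $u_i$, $w_i$ and $c_{i,l}$ with $l\ge\kappa$ lie in a finite set. For $\kappa=m+1$ there is nothing to prove.

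Suppose first that $\kappa_i>\kappa$. Apply Lemma \ref{lem:cbf} to $Z_i\to W_i$, and then Theorem \ref{thm:hmx}(3). For a uniform $r$, the divisor $rJ_i$ is the pullback of a very ample Cartier divisor on $W_i$. Cut $Z_i$ by $\kappa$ general members of $|rJ_i|$. By Lemma \ref{lem:top}, $c_{i,\kappa}$ lies in a DCC set.

Suppose next that $\kappa_i=\kappa$. We claim that $w_i$ lies in a DCC set. Let $W^*\subseteq W$ be the image of $X_i$.

If $W^*$ is a component of $W$, then the sum of $v_{i'}\deg(W_{i'}/W^*)u_{i'}$, over the $i'$ with image $W^*$, lies in $v\Gamma$. By the DCC, $u_i$ lies in a finite set. The claim follows from Lemma \ref{lem:cbf} and Theorem \ref{thm:hmx}(2).

If $W^*$ is not a component, we use Stein degrees, as in \cite{Bir22}. The base change of $X$ to the local ring of $W$ along $W^*$ is connected and $S_2$. So it is connected in codimension one. Hence there is a chain of components from $X_i$ to some $X_{i'}$ with $\kappa_{i'}>\kappa$, in which all members but the last have image $W^*$. Consecutive members share a double divisor dominating $W^*$.

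Use the boundary $B+\alpha f^*G_h$. For each member but the last, take a dlt model, a minimal stratum dominating $W^*$, and the Stein factorization of that stratum over $W^*$. The result is Koll\'ar's spring. It is independent of the choices and is preserved by adjunction to the double divisors \cite[Theorem 4.45]{Kol13}. So one variety $S$ occurs all along the chain. It maps finitely to $W_{i'}$, through the last double divisor. Hence the volume of $L+\alpha\lambda$ on $S$ lies in $r^{-\kappa}\bZ$. This volume is $\deg(S/W_i)\,w_i$, and the degree is bounded by Theorem \ref{thm:birkar}(3). This proves the claim.

Now take $l=\kappa$ in \eqref{eq:sum}. The terms with $\kappa_i>\kappa$ are bounded in number and lie in a DCC set. The terms with $\kappa_i=\kappa$ lie in a DCC set of positive numbers. So the number of nonzero terms is bounded, and each takes finitely many values. As $u_i$ and $w_i$ each satisfy the DCC, they too take finitely many values. This completes the induction.

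\Step{3}{Return to $X$.}
By Theorem \ref{thm:birkar}(1), there is a uniform $\tau$ such that each $(Z_i,\Delta_i+tG_i)$ is stable for $0<t\le\tau$. Theorem \ref{thm:hmx}(3), applied at two values of $t$, bounds the Cartier index of $G_i$. So the coefficients of $f^*G_h$ have bounded denominators. By Lemma \ref{lem:cbf}, $(X,B+(\alpha+\tau)f^*G_h)$ is slc.

Put $a=\alpha+\tau/2$. Then $L+a\lambda$ is ample. By (Sing) and convexity, $(X,B+af^*G_h;A)\to Z$ is a stable minimal model. Its polynomial is $\sigma(a,t)$ and its fiber volume is $v$. Theorem \ref{thm:birkar}(1) gives $e$. The pair $(X,B+sf^*G_h+tA)$ is stable inside the triangle with vertices $(\alpha,0),(a,0),(a,e)$. Theorem \ref{thm:hmx}(3), applied at three rational points in general position, gives $j$.
\end{proof}

\begin{rem}
The set $\Gamma$ was used only to prove the DCC for the Iitaka volumes $w_i$. The removal of $\Gamma$ from Birkar's theorem is announced in \cite{UI26}. We do not use that work.
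\end{rem}

\section{Representability by a Deligne--Mumford stack}\label{sec:stack}

Fix $a,e,j$ as in Theorem \ref{thm:bdd}. To an $\alpha$-stable fibration $f$ with invariant $\Phi$ we attach
\[\cL_f=\cO_X(jNf^*G_h),\qquad\theta_f\colon\Sym^jH\to H^0(X,\cL_f),\quad h_1\cdots h_j\mapsto\prod_i\mu^*(h_i/h).\]
By Lemma \ref{lem:G}, this pair is independent of $h$ up to a unique isomorphism.

\begin{defn}\label{def:family}
Let $S$ be a reduced scheme of finite type. A \emph{family} of $\alpha$-stable fibrations with invariant $\Phi$ is a diagram $(X,B;A)\to Z\to S$ of projective morphisms such that:
\begin{enumerate}
\item $Z\to S$ is flat, $(X,B)\to S$ is locally stable, $qB$ and $A$ are integral relative Mumford divisors, and $A$ is $\bQ$-Cartier;
\item the geometric fibers are $\alpha$-stable with invariant $\Phi$;
\item some pair $(\cL,\theta)$ on $X$ restricts to $(\cL_f,\theta_f)$ on every geometric fiber.
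\end{enumerate}
\end{defn}

Condition (3) says that the divisors $f^*G_h$ vary in a $\bQ$-Cartier family. The pair $(\cL,\theta)$ is unique, because relative Cartier divisors and sections over a reduced base are determined by their fibers.

\begin{thm}\label{thm:stack}
These families are represented by a reduced proper Deligne--Mumford stack $\cM^\alpha_\Phi$ of finite type.
\end{thm}

\begin{proof}
\Step{1}{Construct a separated ambient stack.}
Let $\cK$ be the stack of marked stable pairs $(X,B+\frac a{jN}D+eA)$ of dimension $m+d$ and volume $\sigma(a,e)$, marked by the integral divisors $qB,D,A$. Consider tuples $(X,B,A,\cL,\theta)$ in which $j(K+B)$ and $jA$ are Cartier, $\cL$ is a line bundle, and $\theta\colon\Sym^jH\to H^0(\cL)$ is linear. Put $D_h=\divi\theta(h^j)$. Call $h$ \emph{good} if taking $D=D_h$ gives a point of $\cK$. This is an open condition on the tuple and on $h$. Let $\cN$ be the reduced stack of tuples whose geometric fibers admit a good $h$.

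The open substack where a given $h$ is good is representable and of finite type over $\cK$. Indeed, the Cartier conditions are represented by a locally closed partial decomposition \cite[\S3.3]{Kol23}. We then have $\cL=\cO(D)$, and the choices of $\theta$ form an affine scheme of finite type over it. So $\cN$ is Deligne--Mumford. In the same way, the stack of tuples with a good $h$ is of finite type over $\cK\times H$. It surjects onto $\cN$, so $\cN$ is of finite type.

Given two families over a DVR, some $h$ is good for both. An isomorphism of their generic fibers extends uniquely because $\cK$ is separated, and the extension respects $\theta$. Thus $\cN$ is separated.

\Step{2}{The stable fibrations form a constructible subset.}
By Theorem \ref{thm:bdd}, each of our fibrations gives a point of $\cN$. Conversely, take a point of $\cN$ and a good $h$, and put $G_X=\frac1{jN}D_h$. The point comes from one of our fibrations exactly when:
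\begin{enumerate}
\item[(i)] $K_X+B+\alpha G_X$ and $K_X+B+aG_X$ are semiample;
\item[(ii)] the contraction $f$ defined by their sum is a log Calabi--Yau fibration, $G_X$ descends to its divisor $G_h$, and $\theta=\theta_f$;
\item[(iii)] the numerical invariant is $\Phi$.
\end{enumerate}
Let $S\to\cN$ be a map from an integral scheme of finite type. We check that each condition is constant on a dense open subset of $S$.

After shrinking $S$ and taking an \'etale cover, the normalized family has a simultaneous log resolution. Suppose that (i) holds on one closed fiber. Then both divisors are nef on the generic fiber. In a log smooth family, if one closed fiber has a good minimal model, then every fiber does \cite[Theorem 1.2]{HMX18}. So both divisors are semiample on the normalized generic fiber. By Theorem \ref{thm:hx}(2), (i) holds on the generic fiber, and hence on an open set.

Shrink $S$ further. By generic flatness, the formation of $Z$, $W$, the double loci, $\mu$, $V$ and $G_h$ then commutes with passing to fibers. So (ii) and (iii) are also generically constant. Constructibility follows by Noetherian induction.

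\Step{3}{The subset is closed and proper.}
Consider the family of Theorem \ref{thm:limit}. By Theorem \ref{thm:bdd} and (F), the divisors $j(K_X+B)$, $jA$ and $jf^*G$ are Cartier on its total space. By Theorem \ref{thm:limit}(3), $\theta$ extends. So this family gives a map $\Spec R\to\cN$ with image in our subset. Since $\cN$ is separated, the subset is closed. With its reduced structure it is a proper substack $\cM^\alpha_\Phi$.

\Step{4}{Identify the families.}
By (F), a family as in Definition \ref{def:family} gives a map $S\to\cM^\alpha_\Phi$. Conversely, take such a map with $S$ reduced, and let $\pi\colon X\to S$ be the total space. Put $J_s=K_{X/S}+B+\frac s{jN}\cL$ for rational $s\in(\alpha,a)$.

Over a smooth curve, $J_s$ is relatively semiample by Theorem \ref{thm:limit} and separatedness. By Theorem \ref{thm:fujino}(2), $R^1\pi_*\cO(lJ_s)$ is then torsion-free whenever $l>0$ and $lJ_s$ is Cartier. It follows that $h^0(lJ_s)$ on the fibers is locally constant on $S$. By Grauert's theorem, the sheaves $\pi_*\cO(lJ_s)$ are locally free and commute with base change.

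Hence $J_s$ is relatively semiample. Its ample model $Z$ is flat over $S$, has the right fibers, and does not depend on $s$. In particular $K_{X/S}+B\sim_{\bQ,Z}0$. In any family, $f_*\cO_X=\cO_Z$ by cohomology and base change, and $f$ contracts exactly the $J_s$-trivial curves in the fibers. So the two constructions are inverse.
\end{proof}

\section{Projectivity}\label{sec:proj}

On the universal family $\pi$ over $\cM=\cM^\alpha_\Phi$, the $\bQ$-line bundle
\[J=K_{X/\cM}+B+\tfrac a{jN}\cL+eA\]
is relatively ample. Let $\Lambda=\pi_*(J^{m+d+1})$ be the leading term of the Knudsen--Mumford expansion of $\det\pi_*\cO(lJ)$. Wherever $h$ is good, $\Lambda$ is the CM line bundle of the pairs $(X,B+af^*G_h+eA)$. The next result completes the proof of Theorem \ref{thm:main}.

\begin{thm}
The $\bQ$-line bundle $\Lambda$ is ample on the coarse moduli space of $\cM$.
\end{thm}

\begin{proof}
Every integral closed subspace of the coarse space is the image of a generically finite map $T\to\cM$ from a smooth projective variety. Choose $h$ good at the generic point of $T$. After blowing up $T$, we get a morphism $\psi$ from $T$ to the coarse space of $\cK$. The marked pair determines the fibration, so $\psi$ is generically finite.

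The divisor $D_h$ is effective on $X_T$, although it may contain components of fibers. Apply Theorem \ref{thm:key}(1) to $(X_T,B+\frac a{jN}D_h+eA)$ at each codimension one point of $T$. For divisible $l$, it shows that $\det\pi_*\cO(lJ)$ is the pullback by $\psi$ of the corresponding determinant on $\cK$, plus an effective $\bQ$-divisor. Passing to leading terms, we see that $\Lambda|_T-\psi^*\lambda_{\CM}$ is pseudo-effective. Since $\lambda_{\CM}$ is ample, $\Lambda|_T$ is big.

Taking $T$ to be a curve shows that $\Lambda$ is nef. So its top self-intersection on every integral closed subspace is positive. By the Nakai--Moishezon criterion for algebraic spaces \cite[Theorem 3.11]{Kol90}, it is ample.
\end{proof}

\section{Fibrations over twisted curves}\label{sec:curves}

\subsection{Comparison of the stability conditions}
We recall \cite[Definition 1.1]{IZ26}. The data are a twisted nodal curve $\cC$, a flat projective morphism $\cX\to\cC$ with connected fibers from a demi-normal stack, and an effective integral $\bQ$-Cartier divisor $\cD$. Write $f\colon(X,D)\to C$ for the coarse spaces. The conditions are:
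\begin{enumerate}
\item[(T1)] $K_\cX+c\cD$ is $\bQ$-linearly a pullback from $\cC$;
\item[(T2)] $(\cX,(c+\epsilon_0)\cD)$ is a stable family away from finitely many smooth points of $\cC$;
\item[(T3)] the fibers over smooth points have positive slc threshold for $(\cX,c\cD)$;
\item[(T4)] $K_X+(c+\epsilon^2)D+\epsilon f^*\lambda_\Chow$ is ample for $0<\epsilon\ll1$.
\end{enumerate}
Here $\lambda_\Chow$ is the Chow line bundle of $K_{\cX/\cC}+(c+\epsilon_0)\cD$. As in \cite[\S1.2.2 and \S2.1]{IZ26}, the nodes are balanced and the classifying map in (T2) is representable.

The invariant $\Psi$ fixes the genus, $c$, $d$, $v$ and the polynomial $(K_{\cX/\cC}+(c+t_1)\cD+t_2\cX_p)^{d+1}$. So it fixes $\deg L$, $D^{d+1}$ and $\deg\lambda_\Chow$. We take $\alpha=0$, $B=cD$ and $A=D$, with $qc\in\bZ$.

\begin{lem}\label{lem:compare}
Assume \textup{(T1)} and \textup{(T2)}, and that $\cD$ is relatively ample. Then $f$ is a log Calabi--Yau fibration. There is a constant $b$, depending only on $\cP$, $\epsilon_0$ and $k$, such that
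\[0\le\deg_E\lambda\le b\deg_E\lambda_\Chow\]
for every component $E$ of $C$. Moreover, \textup{(T3)} and \textup{(T4)} hold if and only if $f$ is $0$-stable.
\end{lem}

\begin{proof}
Over a node, $X$ is the quotient of a stable family over $(xy=0)$ by a balanced action. So $X$ is demi-normal, its fiber over the node lies in the double locus, and $\mu$ is regular at the node. The map $\cX\to X$ is crepant and $D$ pulls back to $\cD$ \cite[Proposition 3.14]{IZ26}. This gives the first assertion.

Take a finite cover of $E$ by a smooth curve that maps to $\cC$ and carries a stable model. Let $\ell_l$ be the sum of the local lengths in Theorem \ref{thm:key}. On this curve,
\[\deg\lambda=\tfrac1N\deg\mu^*\cO_P(1)+\ell_k,\qquad\deg\lambda_\Chow=\deg\mu^*\lambda_\CM+\lim_l\frac{(d+1)!\,\ell_l}{l^{d+1}}.\]
The first summands are comparable because $\lambda_\CM$ is ample on $P$. By Theorem \ref{thm:key}(3), the limit is at least $(d+1)\ell_k/\big((2k)^{d+1}\operatorname{rank}V\big)$. This proves the inequality.

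Over the stable locus, the slc centers of $(X,cD)$ are horizontal or lie over nodes, and none lies in $D$. The divisor $G_h$ avoids the nodes and contains the unstable points. So (T3) and (Sing) both say that $(X,cD)$ is slc with no slc center over an unstable point.

Assume (T4). Then $L$ is nef. Suppose that $L$ and $\lambda$ both have degree zero on $E$. Then the family is stable over $E$ and $\mu$ is constant there. So the family becomes a product after a finite cover. The divisor in (T4) has degree zero on a constant section, a contradiction. Hence $L+\epsilon\lambda$ is ample. On each component of $\bar X$, the divisor $K_X+cD$ is pulled back from an ample divisor on a curve or is numerically trivial. In the second case it is torsion \cite{Gon13}. By Theorem \ref{thm:hx}(2), $L$ is semiample.

Conversely, assume (Stab). By the inequality, $L+\epsilon\lambda_\Chow$ is ample for all $\epsilon>0$. Choose $\delta>0$ such that $f^*(L+\lambda_\Chow)+\delta D$ is ample. For small $\epsilon$, the divisor in (T4) is $\epsilon^2/\delta$ times this one plus a nef divisor.
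\end{proof}

\subsection{Proof of Theorem \ref{thm:curves}}
\Step{1}{Map to the moduli of coarse spaces.}
By Lemma \ref{lem:compare}, $\deg\lambda\in\frac1N\bZ$ takes finitely many values. Each value, together with $\Psi$, determines $\sigma$. The model $W$ is a curve or a point, so the fiber volumes are $1$ or $\deg\lambda$. Thus finitely many invariants $\Phi$ occur.

Consider a family as in \cite[Definition 3.1]{IZ26}, over a reduced scheme $S$. Its coarse space satisfies (1) and (2) of Definition \ref{def:family}. By Lemma \ref{lem:bc} and (T2), $V$ is a vector bundle on $\cC$ that commutes with base change. The bundle $(\det V)^{\otimes N}$ descends to $C$, since it equals $\mu^*\cO_P(1)$ near the nodes.

The sections $\mu^*h$ extend across the unstable locus. Indeed, that locus locally lies in a relative Cartier divisor. The polar part of $\mu^*h$ along it is a section of an $S$-flat sheaf that vanishes on all fibers, so it is zero. This gives (3).

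Let $\cM$ be the reduced closed substack of $\coprod_\Phi\cM^0_\Phi$ where $B=cA$. We have identified the families in question with \emph{twisted lifts} of families in $\cM$. These are fibrations over twisted curves that satisfy (T2) and have the given coarse space. The condition in \cite{IZ26} that $\cD$ be flat with $S_1$ fibers holds by (F). As $\Psi$ is locally constant, it suffices to treat the reduced stack $\cT\to\cM$ of all twisted lifts.

\Step{2}{The stack $\cT$ is Deligne--Mumford and quasi-finite over $\cM$.}
Twisted curves with given coarse space form an algebraic stack locally of finite type \cite{Ols07}. Given $\cC$, the stack $\cX$ is finite over $X\times_C\cC$ and flat over $S$. Such finite morphisms also form an algebraic stack locally of finite type \cite{Lie06}.

The following conditions are open on that stack: $\cX$ is flat over $\cC$; its coarse space is $X$; its fibers over the nodes are demi-normal; and the pullback $\cD$ of $D$ contains no component of those fibers or of their double loci. Once they hold, $K_{\cX/S}$ and $\cD$ are $\bQ$-Cartier, being pulled back from $X$. Stability and representability over the nodes are then open too. So $\cT$ is algebraic and locally of finite type.

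Fix a geometric point of $\cM$. On each branch of a node, the map to $\cP$ has a unique representable extension to a root stack \cite[Theorem 3.1]{BV24}. A lift consists of gluing data at the nodes. There are finitely many, because $\cP$ has finite diagonal. The automorphisms of a lift over its coarse space embed in the finite group $\operatorname{Aut}(\cC/C)$.

For an integral base, these extensions and gluing data spread out from the geometric generic point over a cover of a dense open set. After shrinking, they account for the lifts of every fiber, since the relevant Isom schemes are finite. By Noetherian induction, $\cT$ is quasi-compact.

\Step{3}{The map $\cT\to\cM$ is proper.}
Let $X\to C\to\Spec R$ be a family in $\cM$ with a twisted lift over $K$. We argue near a node $z$ of $C_0$, as in \cite{AV02}. A general $G_h$ avoids $z$. So $\mu$ is regular near $z$, and the family is stable over the nearby smooth points of $C\to\Spec R$. We use the purity lemma \cite[Lemma 2.4.1]{AV02}: a map to $\cP$ from a punctured smooth surface extends uniquely if the map to $P$ extends.

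Suppose that the node is smoothed. Then $C$ is locally $(xy=\varpi^l)$, which is the quotient of $C'=(x'y'=\varpi)$ by the group $\boldsymbol\mu_l$. Purity gives a map $[C'/\boldsymbol\mu_l]\to\cP$. Its relative coarse space is a balanced twisted curve with a representable map to $\cP$. Every other such extension receives a map from $[C'/\boldsymbol\mu_l]$, and so coincides with this one.

Suppose that the node persists. After a base change, the twisted curve extends uniquely with the same index along it \cite{Ols07}. Purity extends the map to $\cP$ on both branches. The gluing isomorphism along the nodal gerbe extends uniquely, because $\cP$ has finite diagonal. The kernel of the map on stabilizers is locally constant along the gerbe, so the extension is representable.

In both cases, the coarse space of the resulting family agrees with $X$ away from the fiber over $z$. That fiber has codimension two in both. Both spaces are $S_2$ and polarized over $C$ by $D$, so they are isomorphic. This proves the valuative criterion.

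Hence $\cT$ is proper, and its coarse space is finite over that of $\cM$. It is projective by Theorem \ref{thm:main}.\qed

\end{document}
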